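\documentclass[10pt]{amsart}
\usepackage[a4paper,textwidth=16cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\mA}{\mathcal A}
\newcommand{\mD}{\mathcal D}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\CAlg}{\mathrm{CAlg}}
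\newcommand{\Coalg}{\mathrm{Coalg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cob}{\mathbf\Omega}
\newcommand{\Bc}{\widehat B}
\newcommand{\Ba}{B_{\mathbb A}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Cochain monads and integral homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Rivera, Wierstra and Zeinalian that the simplicial coalgebra of integral chains, taken up to cobar equivalence, determines the homotopy type of a connected space. We also show that every space is determined by its $\Z$-linear symmetric monoidal $\infty$-category of local systems, and every connected space by the Hopf algebra of integral chains on its loop space. None of these results needs a finiteness assumption or a restriction on the fundamental group. The method is to replace the cochain algebra of a space by the lax monoidal monad of cochains with arbitrary coefficients. It also removes the finite type hypothesis from Mandell's theorem on cochains and homotopy type, once cochains are replaced by chains.
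\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the oldest aims of algebraic topology is to describe a homotopy type by linear data. Quillen and Sullivan achieved this rationally \cite{Qu,Su}, and Mandell at a prime \cite{Ma01}. Over the integers, Mandell \cite{Ma06} proved that for nilpotent spaces of finite type
\begin{equation}\label{mandell}
X\simeq Y\quad\Longleftrightarrow\quad C^*(X;\Z)\simeq C^*(Y;\Z)\ \text{ as $\E_\infty$-algebras}.
\end{equation}

Rivera, Wierstra and Zeinalian \cite{RWZ} proposed a version of (\ref{mandell}) for all connected spaces. They consider the simplicial cocommutative coalgebra of chains up to maps that become quasi-isomorphisms under Adams' cobar construction. They prove that this invariant determines the fundamental group, and that it determines the homotopy type rationally and at each prime separately. They conjecture that it determines the integral homotopy type, and prove this when the universal cover is of finite type. That hypothesis already fails for $S^1\vee S^2$.

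The difficulty is to glue. The rationalization and the completions of a space of infinite type are glued along a map which involves a completion followed by a rationalization. This composite is not an extension of scalars, so it cannot be reached by changing the ground ring of an algebra or coalgebra.

We overcome this by passing to lax monoidal functors. In a similar spirit, Heine \cite{He} treats an algebra as a special case of a monad and relates structure on a monad to structure on a right adjoint that induces it. Let $\Loc(X)$ be the $\infty$-category of local systems of $\Z$-module spectra on a connected space $X$. The maps $c\colon X\to *$ and $x\colon *\to X$ give two monads on $\Mod_\Z$:
\begin{center}
\begin{tabular}{|l|l|l|}\hline
Right adjoint & Monad & Value at $\Z$\\ \hline
$c_*\colon\Loc(X)\to\Mod_\Z$ & $P\mapsto P^X$, lax symmetric monoidal & cochains on $X$\\ \hline
$x^*\colon\Loc(X)\to\Mod_\Z$ & $P\mapsto\Z[\Omega X]\otimes P$, oplax symmetric monoidal & chains on $\Omega X$\\ \hline
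\end{tabular}
\end{center}
The first monad remembers more than the cochain algebra. It also lives in the same $\infty$-category as completion, rationalization and their composite, which are all lax symmetric monoidal functors. This is where we glue. The second monad determines $\Loc(X)$ with its tensor product, by Heine's duality between monads and monadic morphisms.

Our main result settles the conjecture:

\begin{theorem}[Theorem \ref{rwz}]\label{A}
Two reduced Kan complexes are homotopy equivalent if and only if their simplicial coalgebras of integral chains are connected by a zigzag of cobar equivalences of flat connected simplicial cocommutative coalgebras.
\end{theorem}

We prove a Tannakian counterpart, in which no fiber functor is given:

\begin{theorem}[Theorem \ref{tannaka}]\label{B}
Two spaces $X,Y$ are equivalent if and only if $\Loc(X)$ and $\Loc(Y)$ are equivalent as $\Z$-linear symmetric monoidal $\infty$-categories.
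\end{theorem}

The duality turns Theorem \ref{B} into a statement about Hopf algebras:

\begin{corollary}[Corollary \ref{hopf}]
Two pointed connected spaces $X,Y$ are equivalent if and only if $\Z[\Omega X]$ and $\Z[\Omega Y]$ are equivalent as cocommutative bialgebras in $\Mod_\Z$.
\end{corollary}

Both theorems rest on a computation of maps between $\E_\infty$-coalgebras. We write $\widehat Y$ for the product of the $p$-completions of $Y$, and $\Lambda$ for the free loop space.

\begin{theorem}[Theorem \ref{points}]\label{C}
For connected nilpotent spaces $Y$ there is a natural equivalence
$$\Map_{\Coalg_\Z}(\Z,\Z[Y])\simeq Y\times_{\widehat Y}\Lambda\widehat Y.$$
\end{theorem}

Projecting to $Y$, we obtain (\ref{mandell}) without finiteness and in families:

\begin{corollary}[Corollary \ref{families}]\label{D}
Two diagrams of connected nilpotent spaces are equivalent if and only if the associated diagrams of $\E_\infty$-coalgebras of integral chains are equivalent.
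\end{corollary}

The proof of Theorem \ref{C} has three steps. We first show that maps out of a cochain monad can be computed along Postnikov towers. We then treat Eilenberg--Mac Lane spaces: their chains are polynomial in each degree as functors of the group, and this reduces the necessary estimates to groups of finite rank. Finally we glue. The gluing map is defined on the free loop space, so by the Yoneda lemma it is determined by its value on the circle, which lies in a connected space. To deduce Theorems \ref{A} and \ref{B} we apply Corollary \ref{D} to universal covers with their deck transformations.

\subsubsection*{Relation to other work}

For spaces of finite type, Theorem \ref{C} is in substance due to Mandell \cite{Ma06}, including the appearance of the free loop space and the use of the arithmetic square. Bachmann and Burklund \cite{BB} removed the finiteness assumptions from Mandell's $p$-adic theorem, and their result is an essential input here (Theorem \ref{bb}). Working with lax monoidal functors amounts to working with coalgebras in pro-objects, a technique that should be compared with theirs. The invariance of chains under square-zero extensions (Proposition \ref{etale}) is a form of a theorem of Riedel \cite{Ri}; we prove the version we need.

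The conjecture, the fundamental bialgebra and the algebraic universal cover in Section \ref{simplicial} come from \cite{RWZ}. Simplicial coalgebras over a field were studied by Goerss \cite{Go} and by Raptis and Rivera \cite{RR}. Yuan \cite{Yu}, Horel \cite{Ho} and Antieau \cite{An} obtain fully faithful integral models under finiteness and nilpotence assumptions by adding structure to cochains. Blomquist and Harper \cite{BH} model simply connected spaces by coalgebras over the Bousfield--Kan comonad. We add no structure to the chains, and our invariants are complete but not fully faithful (Remark \ref{notfull}).

\subsubsection*{Notation and terminology}

We use the language of \cite{HA} and homological grading. We write
\begin{itemize}
\item $\mS$ for the $\infty$-category of spaces and $\Nil\subset\mS$ for the full subcategory of connected nilpotent spaces, with unbased maps;
\item $\Map$ for mapping spaces, $\map$ for mapping spectra, and $\Lambda Y:=\Map(S^1,Y)$;
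\item $\Coalg_R$ for the $\infty$-category of $\E_\infty$-coalgebras in $\Mod_R$, and $R[-]\colon\mS\to\Coalg_R$ for the chains functor, which preserves colimits and has the right adjoint $\Map(R,-)$;
\item $\widehat P:=\prod_p\lim_j\Z/p^j\otimes P$ for the completion of $P\in\Mod_\Z$;
\item $\widehat Y_p$ for the $p$-completion of $Y\in\Nil$, and $\widehat Y:=\prod_p\widehat Y_p$.
\end{itemize}
We use the following classical facts \cite{BK,MP}. The space $\widehat Y$ lies in $\Nil$ and is complete. The map $Y\to\widehat Y$ is a mod $p$ homology equivalence for all $p$. Completion preserves fiber sequences in $\Nil$ and the connectivity of maps, and the completion of $K(M,n)$ is $\Omega^\infty(\widehat M[n])$.

\section{Cochain monads}

In this section we define the points of a space with values in a lax monoidal functor and develop the tools to compute them.

\subsection{Lax monoidal functors as algebras}

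\begin{notation}
Let $\mD\subset\Mod_\Z$ be the full subcategory of bounded below modules. Let $\mA:=\Ind(\mD^\op)$, formed in a larger universe. This is the $\infty$-category of exact functors from $\mD$ to large spectra. The Yoneda embedding sends $P$ to $h^P:=\map(P,-)$, and $\map(h^P,F)\simeq F(P)$.
\end{notation}

Limits and colimits in $\mA$ are formed objectwise. There is a unique presentably symmetric monoidal structure on $\mA$ for which $h\colon\mD^\op\to\mA$ is symmetric monoidal. It is the Day convolution, so $\CAlg(\mA)$ is the $\infty$-category of exact lax symmetric monoidal functors from $\mD$ to spectra; see \cite[Corollary 4.8.1.14]{HA} and \cite{Ni}.

\begin{definition}
The \emph{cochain monad} of a space $Y$ is $h^Y:=h^{\Z[Y]}\in\CAlg(\mA)$.
\end{definition}

Thus $h^Y(P)=P^Y$, and $h^Y$ underlies the monad $c_*c^*$ of the introduction. We will only need its lax symmetric monoidal structure.

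\begin{definition}
A \emph{coefficient functor} is an algebra $B\in\CAlg(\mA)$ such that $B(P)$ is $d$-connective whenever $P$ is $d$-connective. The space of \emph{$B$-points} of a space $Y$ is
$$Y(B):=\Map_{\CAlg(\mA)}(h^Y,B).$$
\end{definition}

The space $Y(B)$ preserves limits in $B$ and finite products in $Y$. Since $h^*$ is the unit of $\mA$, there is a map $\eta\colon Y\to Y(B)$, natural in $Y$ and $B$.

\begin{example}\label{rings}
Let $R$ be a connective $\E_\infty$-algebra over $\Z$. Its image in the $\Z$-linear $\infty$-category $\mA$ is the coefficient functor $B_R(P):=R\otimes P$. We write $Y(R):=Y(B_R)$.

Let $\mD_R$ be the $\infty$-category of bounded below $R$-modules. Extension of scalars induces a symmetric monoidal functor $\mA\to\Ind(\mD_R^\op)$. Its right adjoint is restriction, which sends the unit to $B_R$. Hence
$$Y(R)\simeq\Map_{\Coalg_R}(R,R[Y]),\qquad \Map(X,Y(R))\simeq\Map_{\Coalg_R}(R[X],R[Y]).$$
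\end{example}

\begin{example}
Let $\Bc:=\prod_p\lim_jB_{\Z/p^j}$, and let $\Ba$ be its rationalization. Then $\Bc(P)=\widehat P$ and $\Ba(P)=\Q\otimes\widehat P$, and both are coefficient functors. The arithmetic square of modules shows that $B_\Z\simeq B_\Q\times_{\Ba}\Bc$. So for every space $Y$ we have
\begin{equation}\label{square}
Y(\Z)\simeq Y(\Q)\times_{Y(\Ba)}Y(\Bc).
\end{equation}
\end{example}

\subsection{Negligible functors}

\begin{definition}
Let $B\in\CAlg(\mA)$. An object $N\in\mA$ is \emph{$B$-acyclic} if $\map(N\otimes h^V,B)=0$ for all $V\in\mD$. It is \emph{negligible} if it is a filtered colimit of objects $h^{P_i}$ such that for every $d$ the pro-group $\{H_dP_i\}$ is zero.
\end{definition}

\begin{lemma}\label{invariance}
Let $A\to A'$ be a map in $\CAlg(\mA)$ whose cofiber $N$ in $\mA$ is $B$-acyclic. Then $\Map_{\CAlg(\mA)}(A',B)\to\Map_{\CAlg(\mA)}(A,B)$ is an equivalence.
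\end{lemma}

\begin{proof}
The objects $N\otimes h^V$ generate a localizing tensor ideal, so the corresponding localization of $\mA$ is symmetric monoidal \cite[Proposition 2.2.1.9]{HA}. It inverts $A\to A'$, and $B$ is local.
\end{proof}

\begin{example}\label{complete}
Let $Y\to Y'$ be a mod $p$ homology equivalence. The cofiber of $h^{Y'}\to h^Y$ is $h^P$ with $P/p=0$. Hence $Y(R)\simeq Y'(R)$ for every field $R$ of characteristic $p$. Similarly, for $Y\in\Nil$ we have $Y(\Bc)\simeq\widehat Y(\Bc)$ and $Y(\Ba)\simeq\widehat Y(\Ba)$.
\end{example}

\begin{lemma}\label{negligible}
A negligible object is $B$-acyclic for every coefficient functor $B$.
\end{lemma}

\begin{proof}
Let $N=\colim h^{P_i}$ be as in the definition. The universal coefficient sequence shows that $\colim_i\map(P_i,Q)=0$ if $Q$ is an abelian group, and hence if $Q$ is a bounded complex. Take $Q=\tau_{\le m}P_i$. We find that for all $i$ and $m$ some transition map $P_j\to P_i$ factors through $\tau_{>m}P_i$.

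Let $V\in\mD$. It follows that suitable transition maps $B(P_j\otimes V)\to B(P_i\otimes V)$ factor through spectra of arbitrarily high connectivity. So for every $e$ the pro-spectrum $\{\tau_{\le e}B(P_i\otimes V)\}$ is zero. Therefore
$$\map(N\otimes h^V,B)\simeq\lim_iB(P_i\otimes V)\simeq\lim_e\lim_i\tau_{\le e}B(P_i\otimes V)=0.\qedhere$$
\end{proof}

\subsection{Postnikov towers}

\begin{definition}
A functor $F$ from $\Nil$ to spaces is \emph{Postnikov continuous} if the following conditions hold:
\begin{enumerate}
\item The space $F(*)$ is contractible, and $F$ preserves fiber sequences $Y'\to Y\to K(M,n)$ with $n\ge2$.
\item For every tower $\{Y_i\}$ under $Y$ in $\Nil$ such that the connectivity of $Y\to Y_i$ tends to infinity, the map $F(Y)\to\lim F(Y_i)$ is an equivalence.
\end{enumerate}
\end{definition}

The inclusion $\Nil\subset\mS$ and the functor $Y\mapsto\widehat Y$ are Postnikov continuous. So is a pullback of Postnikov continuous functors.

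\begin{proposition}\label{continuous}
For every coefficient functor $B$ the functor $Y\mapsto Y(B)$ is Postnikov continuous.
\end{proposition}

\begin{proof}
(1): Let $K=K(M,n)$, and let $\{\Tot_s\}$ be the tower of partial totalizations of the cobar construction $\Z[Y\times K^{\times\bullet}]$. The pushout $h^Y\otimes_{h^K}h^*$ is the realization of the bar construction, so it is $\colim_sh^{\Tot_s}$.

Since $K$ is simply connected, the Eilenberg--Moore theorem \cite{EM} gives $\Z[Y']\simeq\lim_s\Tot_s$. The $s$-th layer of the tower is $(\Z[Y]\otimes\widetilde\Z[K]^{\otimes s})[-s]$, where $\widetilde\Z[K]$ denotes the reduced chains. This layer is $s$-connective. Thus the fiber $P_s$ of $\Z[Y']\to\Tot_s$ has connectivity tending to infinity. The cofiber $\colim_sh^{P_s}$ of $h^Y\otimes_{h^K}h^*\to h^{Y'}$ is therefore negligible. We apply Lemmas \ref{invariance} and \ref{negligible}.

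(2): The cofiber of $\colim h^{Y_i}\to h^Y$ is negligible for the same reason, and we conclude in the same way.
\end{proof}

\begin{lemma}\label{devissage}
A natural transformation between Postnikov continuous functors is an equivalence if it is an equivalence at $K(M,n)$ for all free abelian groups $M$ and all $n\ge2$.
\end{lemma}

\begin{proof}
Let $0\to M_1\to M_0\to M\to0$ be a free resolution of an abelian group. For $n\ge1$ the space $K(M,n)$ is the fiber of $K(M_1,n+1)\to K(M_0,n+1)$. This treats all Eilenberg--Mac Lane spaces. Every $Y\in\Nil$ has a tower as in (2) such that $Y_0=*$ and $Y_{i+1}$ is the fiber of a map $Y_i\to K(M_i,n_i)$ with $n_i\ge2$.
\end{proof}

\subsection{From finite to infinite rank}

Next we show that certain functors attached to a free abelian group are negligible as soon as their values at $\Z$ vanish for groups of finite rank.

Let $P$ be a functor from finitely generated free abelian groups to $\mD$. The coordinate projections give a decomposition into cross effects, natural in $P$:
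\begin{equation}\label{cross}
P(\Z^J)\simeq\bigoplus_{J'\subset J}P_{|J'|}.
\end{equation}

\begin{definition}
Let $\mP$ be the $\infty$-category of those functors $P$ whose values have finitely generated homology groups and for which the connectivity of $P_r$ tends to infinity with $r$.
\end{definition}

Cross effects are exact in $P$, and $(P\otimes Q)_r$ is the sum of the modules $P_{|J|}\otimes Q_{|J'|}$ over all pairs with $J\cup J'=\{1,\dots,r\}$. Hence $\mP$ is stable and symmetric monoidal under the objectwise tensor product. For $n\ge1$ it contains $L\mapsto L[n]$. It also contains the coaugmented coalgebra $L\mapsto\Z[K(L,n)]$, whose $r$-th cross effect is $\widetilde\Z[K(\Z,n)]^{\otimes r}$.

\begin{construction}
There are two kinds of colimit preserving symmetric monoidal functors out of $\Ind(\mP^\op)$.
\begin{enumerate}
\item Let $L$ be free of finite rank. We extend $P\mapsto\map(P(L),\Z)$ to a functor $\rho_L\colon\Ind(\mP^\op)\to\Mod_\Z$. It is symmetric monoidal since the modules $P(L)$ are bounded below with finitely generated homology groups.
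\item Let $M$ be free with basis $I$, and set $P(M):=\colim_JP(\Z^J)$, where $J$ runs through the finite subsets of $I$. By (\ref{cross}) this module is bounded below. We extend $P\mapsto h^{P(M)}$ to a functor $\sigma_M\colon\Ind(\mP^\op)\to\mA$.
\end{enumerate}
\end{construction}

\begin{proposition}\label{rank}
Let $N\in\Ind(\mP^\op)$ be such that $\rho_L(N)=0$ for all $L$. Then $\sigma_M(N)$ is negligible for every free abelian group $M$.
\end{proposition}

\begin{proof}
We represent $N$ by a pro-object $\{P^i\}$ of $\mP$. Fix $i$ and $d$. Choose $r$ such that $H_d(P^i_s)=0$ for $s>r$, and let $L=\Z^r$. The module $Q:=\tau_{\le d}P^i(L)$ is perfect, so
$$\colim_j\map(P^j(L),Q)\simeq\rho_L(N)\otimes Q=0.$$
Hence some transition map $P^j\to P^i$ induces zero on $H_d$ at $L$.

By (\ref{cross}) the map $H_d(P^j_s)\to H_d(P^i_s)$ then vanishes for $s\le r$. It vanishes for $s>r$ because its target does. Using (\ref{cross}) again, we see that $P^j\to P^i$ induces zero on $H_d$ at every $\Z^J$, and so at $M$.
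\end{proof}

\section{The points of a nilpotent space}

In this section we compute the three terms on the right of (\ref{square}) and glue them (Theorem \ref{points}).

\subsection{Rational points}

Let $V$ be a connective $\Z$-module. The counit $\Z[\Omega^\infty V]\to V$ induces a map of algebras $\Sym(h^V)\to h^{\Omega^\infty V}$. So we obtain a map
\begin{equation}\label{lin}
(\Omega^\infty V)(B)\to\Omega^\infty B(V),
\end{equation}
natural in $V$ and $B$. Its composite with $\eta$ is induced by the unit $B_\Z\to B$.

\begin{proposition}\label{rational}
Let $B$ be a coefficient functor with values in rational spectra. The map (\ref{lin}) is an equivalence for $V=M[n]$, where $M$ is any abelian group and $n\ge1$.
\end{proposition}

\begin{proof}
By Proposition \ref{continuous} both sides preserve the fiber sequence $M[n]\to M_1[n+1]\to M_0[n+1]$ of a free resolution. So we may assume that $M$ is free.

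The map $\Sym(h^{M[n]})\to h^{K(M,n)}$ is the image under $\sigma_M$ of the corresponding map of algebras in $\Ind(\mP^\op)$. Let $N$ be the cofiber of the latter. Then $\rho_L(\Q\otimes N)$ is the cofiber of
$$\Sym_\Q(\mathrm{Hom}(L,\Q)[-n])\to C^*(K(L,n);\Q).$$
This cofiber vanishes because the rational cohomology of $K(L,n)$ is the free graded commutative algebra on $\mathrm{Hom}(L,\Q)$ in degree $n$. By Proposition \ref{rank} the object $\Q\otimes\sigma_M(N)$ is negligible, hence $B$-acyclic. Since $B$ is rational, $\sigma_M(N)$ is $B$-acyclic as well. We apply Lemma \ref{invariance}.
\end{proof}

\begin{corollary}\label{circle}
The space $S^1(\Ba)$ is connected.
\end{corollary}

\begin{proof}
It is equivalent to $K(\Q\otimes\widehat\Z,1)$.
\end{proof}

\begin{corollary}\label{fracture}
For every $Y\in\Nil$ the following natural square is a pullback:
$$\xymatrix{Y\ar[r]^-\eta\ar[d]&Y(\Q)\ar[d]\\ \widehat Y\ar[r]^-\eta&\widehat Y(\Ba).}$$
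\end{corollary}

\begin{proof}
By Example \ref{complete} and Proposition \ref{continuous} all four corners are Postnikov continuous in $Y$. By Lemma \ref{devissage} we may assume that $Y=\Omega^\infty V$ with $V=M[n]$. Then $\widehat Y=\Omega^\infty\widehat V$.

For $B=\Ba$ both sides of (\ref{lin}) invert the map $V\to\widehat V$, so (\ref{lin}) is an equivalence for $\widehat V$ too. Hence (\ref{lin}) identifies the square with the image under $\Omega^\infty$ of the arithmetic square of $V$.
\end{proof}

\subsection{$p$-adic points}

We use the following result.

\begin{theorem}[Bachmann--Burklund \cite{BB}]\label{bb}
The functor $\overline\F_p[-]$ from $p$-complete nilpotent spaces to $\Coalg_{\overline\F_p}$ is fully faithful.
\end{theorem}

\begin{proposition}\label{frobenius}
For $Y\in\Nil$ there are natural equivalences $Y(\overline\F_p)\simeq\widehat Y_p$ and $Y(\F_p)\simeq\Lambda\widehat Y_p$. Under these, $\eta\colon Y\to Y(\overline\F_p)$ is the $p$-completion and $Y(\F_p)\to Y(\overline\F_p)$ is evaluation at the base point of $S^1$.
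\end{proposition}

\begin{proof}
By Theorem \ref{bb} and Examples \ref{rings} and \ref{complete} the maps
$$\widehat Y_p\xrightarrow{\eta}\widehat Y_p(\overline\F_p)\leftarrow Y(\overline\F_p)$$
are equivalences. Let $\Z$ act on $\overline\F_p$ by the Frobenius. Since $\eta$ is natural in the coefficient functor, both maps are equivariant for the trivial action on $\widehat Y_p$.

The Artin--Schreier sequence shows that $B_{\F_p}\simeq(B_{\overline\F_p})^{h\Z}$. Thus $Y(\F_p)\simeq Y(\overline\F_p)^{h\Z}\simeq\Lambda\widehat Y_p$.
\end{proof}

Next we lift from $\F_p$ to $\Z/p^j$. For an augmented commutative algebra $A$ in a presentably symmetric monoidal stable $\infty$-category let $\cot(A):=L_A\otimes_A1$ be the cotangent fiber \cite[\S7.3]{HA}. The functor $\cot$ preserves colimits and commutes with colimit preserving symmetric monoidal functors. In particular $\cot(1\otimes_A1)\simeq\cot(A)[1]$.

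\begin{lemma}\label{cot}
For $L$ free of finite rank and $n\ge1$, the $\F_p$-algebra $C^*(K(L,n);\F_p)$ has vanishing cotangent fiber.
\end{lemma}

\begin{proof}
The Eilenberg--Moore theorem reduces this to $n=1$, and the K\"unneth formula reduces it to $L=\Z$. The algebra $C^*(S^1;\F_p)$ is the colimit of the algebras $A_j:=C^*(K(\Z/p^j,1);\F_p)$.

Since $\Z/p^j$ is a $p$-group, Dwyer's convergence theorem \cite{Dw} identifies $\F_p\otimes_{A_j}\F_p$ with the algebra of functions $\Z/p^j\to\F_p$. This algebra is \'etale, so $\cot(A_j)=0$.
\end{proof}

\begin{proposition}\label{etale}
For every $Y\in\Nil$ and $j\ge1$ the map $Y(\Z/p^{j+1})\to Y(\Z/p^j)$ is an equivalence.
\end{proposition}

\begin{proof}
We first prove that $\alpha\colon Y(\F_p\oplus\F_p[1])\to Y(\F_p)$ is an equivalence, where the source uses the trivial square-zero extension. By Lemma \ref{devissage} we may assume that $Y=K(M,n)$ with $M$ free. Then $\alpha$ is a map of group objects and has a section. So it suffices to see that its fiber over the base point is contractible.

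This fiber is $\Map(\cot(h^Y),B_{\F_p}[1])$, the underlying space of a shift of $\map(\cot(h^Y)/p,B_\Z)$. Let $A\in\CAlg(\Ind(\mP^\op))$ be the augmented algebra given by $L\mapsto\Z[K(L,n)]$. Lemma \ref{cot} says that $\rho_L(\cot(A)/p)=0$ for all $L$. By Proposition \ref{rank} the object $\cot(h^Y)/p\simeq\sigma_M(\cot(A)/p)$ is negligible. So the fiber is contractible by Lemma \ref{negligible}.

Now let $R=\Z/p^j$. We have $R\oplus\F_p[1]\simeq R\times_{\F_p}(\F_p\oplus\F_p[1])$, so $Y(R\oplus\F_p[1])\to Y(R)$ is an equivalence. Hence every section $R\to R\oplus\F_p[1]$ induces an equivalence on points. The square-zero extension $\Z/p^{j+1}\to R$ is a pullback of such a section \cite[\S7.4.1]{HA}.
\end{proof}

Propositions \ref{frobenius} and \ref{etale} give the following corollary:

\begin{corollary}\label{padic}
For $Y\in\Nil$ there is a natural equivalence $Y(\Bc)\simeq\prod_pY(\F_p)\simeq\Lambda\widehat Y$.
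\end{corollary}

\subsection{Integral points}

It remains to understand the map $Y(\Bc)\to Y(\Ba)$.

\begin{construction}\label{gamma}
Let $\gamma\in S^1(\Bc)$ correspond under Corollary \ref{padic} to the completion map $S^1\to\widehat{S^1}$. The functor $\Lambda$ on $\Nil$ is corepresented by $S^1$. So $\gamma$ determines a natural transformation $\gamma_W\colon\Lambda W\to W(\Bc)$ for $W\in\Nil$.

By the Yoneda lemma, Corollary \ref{padic} identifies $\gamma_W$ with the map $\Lambda W\to\Lambda\widehat W$ induced by completion. In particular $\gamma_W$ is an equivalence if $W$ is complete.
\end{construction}

\begin{lemma}\label{glue}
There is a commutative square of functors of $W\in\Nil$:
$$\xymatrix{\Lambda W\ar[r]^-{\gamma_W}\ar[d]_\ev&W(\Bc)\ar[d]\\ W\ar[r]^-\eta&W(\Ba).}$$
\end{lemma}

\begin{proof}
By the Yoneda lemma the space of natural transformations $\Lambda W\to W(\Ba)$ is $S^1(\Ba)$. It is connected by Corollary \ref{circle}.
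\end{proof}

We fix such a square and can now prove the main theorem of this section.

\begin{theorem}\label{points}
For $Y\in\Nil$ there is a natural equivalence $Y(\Z)\simeq Y\times_{\widehat Y}\Lambda\widehat Y$. The projection $\varepsilon\colon Y(\Z)\to Y$ has the following properties:
\begin{enumerate}
\item For $R=\Q$ and $R=\overline\F_p$, the composite $\eta\circ\varepsilon\colon Y(\Z)\to Y(R)$ is homotopic to the map induced by $\Z\to R$.
\item The composite $\varepsilon\circ\eta\colon Y\to Y$ is naturally homotopic to the identity.
\end{enumerate}
\end{theorem}

\begin{proof}
We have the following chain of natural equivalences:
\begin{align*}
Y(\Z)&\simeq Y(\Q)\times_{\widehat Y(\Ba)}\widehat Y(\Bc)&&\text{by (\ref{square}) and Example \ref{complete},}\\
&\simeq Y(\Q)\times_{\widehat Y(\Ba)}\Lambda\widehat Y&&\text{by Construction \ref{gamma},}\\
&\simeq\bigl(Y(\Q)\times_{\widehat Y(\Ba)}\widehat Y\bigr)\times_{\widehat Y}\Lambda\widehat Y&&\text{by Lemma \ref{glue},}\\
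&\simeq Y\times_{\widehat Y}\Lambda\widehat Y&&\text{by Corollary \ref{fracture}.}
\end{align*}

(1): For $R=\Q$ this holds by construction. The composite of $\varepsilon$ with $Y\to\widehat Y_p$ is by construction the map
$$Y(\Z)\to Y(\F_p)\simeq\Lambda\widehat Y_p\xrightarrow{\ev}\widehat Y_p.$$
So the case $R=\overline\F_p$ follows from Proposition \ref{frobenius}.

(2): The inclusion $\Nil\subset\mS$ is corepresented by the point, so its space of endomorphisms is contractible.
\end{proof}

\begin{remark}\label{notfull}
By Theorem \ref{points} the space $\Map(X,Y)$ is a natural retract of $\Map_{\Coalg_\Z}(\Z[X],\Z[Y])$ for every space $X$ and every $Y\in\Nil$. It is usually a proper retract: for $Y=K(\Z,n)$ we have $\pi_{n-1}(Y(\Z))\cong\widehat\Z$.
\end{remark}

\section{Reconstruction of homotopy types}

In this section we deduce the theorems of the introduction from Theorem \ref{points}.

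\subsection{Reconstruction from $\E_\infty$-coalgebras}

\begin{corollary}\label{families}
Let $S$ be a small $\infty$-category and $X,Y\colon S\to\Nil$ functors. If $\Z[X]$ and $\Z[Y]$ are equivalent in $\Fun(S,\Coalg_\Z)$, then $X$ and $Y$ are equivalent in $\Fun(S,\Nil)$.
\end{corollary}

\begin{proof}
An equivalence $\varphi\colon\Z[X]\to\Z[Y]$ is adjoint to a natural transformation $X\to Y(\Z)$. Let $f\colon X\to Y$ be its composite with $\varepsilon$.

By Theorem \ref{points}(1) and Example \ref{rings} we have $R[f_s]\simeq R\otimes\varphi_s$ for all $s\in S$ and for $R=\Q$ and $R=\overline\F_p$. So $f_s$ is an integral homology equivalence. A homology equivalence between nilpotent spaces is an equivalence \cite{Dr}.
\end{proof}

\begin{corollary}\label{covers}
Let $X,Y$ be connected spaces whose fundamental groups are identified with a group $\pi$, and let $\widetilde X,\widetilde Y$ be their universal covers. If $\Z[\widetilde X]\simeq\Z[\widetilde Y]$ in $\Fun(B\pi,\Coalg_\Z)$, then $X\simeq Y$.
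\end{corollary}

\begin{proof}
We apply Corollary \ref{families} with $S=B\pi$ and pass to homotopy orbits.
\end{proof}

\subsection{Reconstruction from local systems}

\begin{notation}
For a space $X$ let $\Loc(X):=\Fun(X,\Mod_\Z)$, with the objectwise tensor product and t-structure. Let $c^*\colon\Mod_\Z\to\Loc(X)$ be the constant functor and $c_!$ its left adjoint. A symmetric monoidal functor $\Phi\colon\Loc(X)\to\Loc(Y)$ is \emph{$\Z$-linear} if it is equipped with a symmetric monoidal equivalence $\Phi c^*\simeq c^*$.
\end{notation}

\begin{proposition}\label{texact}
Let $X,Y$ be connected spaces. Every $\Z$-linear symmetric monoidal equivalence $\Phi\colon\Loc(X)\to\Loc(Y)$ is t-exact.
\end{proposition}

\begin{proof}
Choose points $x\in X$ and $y\in Y$. The object $G:=x_!\Z$ is compact, so $\Phi G$ lies in the thick subcategory generated by $y_!\Z$. Hence $D:=y^*\Phi G$ is bounded below. The projection formula gives $G\otimes V\simeq x_!x^*V\simeq G\otimes c^*x^*V$ for all $V\in\Loc(X)$. Applying $y^*\Phi$ we obtain
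\begin{equation}\label{torsor}
D\otimes y^*\Phi V\simeq D\otimes x^*V.
\end{equation}

Let $R$ be $\Q$ or $\F_p$. Then $\Phi$ induces an equivalence $\Phi_R\colon\Fun(X,\Mod_R)\to\Fun(Y,\Mod_R)$. We have $R\otimes D\ne0$, because $R\otimes G\neq0$ and $y^*\Phi$ is conservative. Over a field the lowest degrees of nonzero homology add under tensor products. So (\ref{torsor}) shows that $\Phi_R$ preserves and reflects connective objects. Passing to right orthogonals, we see that $\Phi_R$ is t-exact.

A $\Z$-module $W$ has homology in degrees $\le0$ if and only if $\Q\otimes W$ has homology in degrees $\le0$ and every $\F_p\otimes W$ has homology in degrees $\le1$. Indeed, $H_{d+1}(\F_p\otimes W)$ surjects onto the $p$-torsion of $H_d(W)$. Hence $\Phi$ preserves and reflects coconnective objects, and so it is t-exact.
\end{proof}

\begin{theorem}\label{tannaka}
Let $X,Y$ be spaces. If there is a $\Z$-linear symmetric monoidal equivalence $\Phi\colon\Loc(X)\to\Loc(Y)$, then $X\simeq Y$.
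\end{theorem}

\begin{proof}
The components of $X$ correspond to the primitive idempotents in the endomorphism ring of the unit of $\Loc(X)$. These idempotents cut out the local systems on the components. So we may assume that $X$ and $Y$ are connected. Let $\pi_X,\pi_Y$ be their fundamental groups.

The heart of $\Loc(X)$ is the category of $\Z[\pi_X]$-modules. Its torsion-free objects form a full symmetric monoidal subcategory of $\Loc(X)$ which is an ordinary category. So an $\E_\infty$-coalgebra structure on such an object is an ordinary cocommutative coalgebra structure.

Let $P_X$ be the coalgebra in $\Loc(X)$ of fiberwise chains on $\widetilde X\to X$. It is the regular representation $\Z[\pi_X]$, and its group of coalgebra automorphisms is the group $\pi_X$ of deck transformations. We write this action on the right. The map
\begin{equation}\label{galois}
\bigoplus_{g\in\pi_X}P_X\to P_X\otimes P_X
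\end{equation}
with components $(\id\otimes g)\circ\Delta$ is an isomorphism.

On coalgebras the left adjoint of $c^*$ is again the colimit $c_!$ over $X$. So $c_!P_X\simeq\Z[\widetilde X]$ in $\Fun(B\pi_X,\Coalg_\Z)$. Moreover $c_!\Phi\simeq c_!$ on coalgebras, since $\Phi$ is $\Z$-linear.

Let $P:=\Phi P_X$. By Proposition \ref{texact} it is a nonzero projective $\Z[\pi_Y]$-module, and in particular a free abelian group. It is a cocommutative coalgebra with a right $\pi_X$-action for which the analogue of (\ref{galois}) is bijective. By Proposition \ref{minkowski} the set $T$ of grouplike elements of $P$ is a basis. The group $\pi_Y$ permutes $T$.

This action is transitive, because $H_0(c_!P)\cong H_0(\widetilde X)=\Z$. If $H$ is a stabilizer, then $\Z$ is a summand of the projective $\Z[H]$-module $\Z[T]$, and this forces $H=1$. Hence $P\cong P_Y$ as coalgebras in $\Loc(Y)$.

So $\Phi$ identifies the automorphism groups $\pi_X$ of $P_X$ and $\pi_Y$ of $P_Y$. Applying $c_!$ gives an equivariant equivalence of coalgebras $\Z[\widetilde X]\simeq\Z[\widetilde Y]$. We conclude by Corollary \ref{covers}.
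\end{proof}

\subsection{Reconstruction from the Hopf algebra of the loop space}

We use Heine's duality \cite[Theorem 1.1, Corollary 1.2]{He}. It states that in an $(\infty,2)$-category with Eilenberg--Moore objects, the $\infty$-category of monads on a given object is opposite to the $\infty$-category of monadic morphisms to that object.

It applies to symmetric monoidal $\infty$-categories and oplax symmetric monoidal functors. There the Eilenberg--Moore object of a monad is its $\infty$-category of algebras, with the tensor product lifted along the forgetful functor \cite[Theorem 1.11]{He}. A cocommutative bialgebra $H$ in $\Mod_\Z$ gives such a monad $H\otimes(-)$.

\begin{corollary}\label{hopf}
Let $X,Y$ be pointed connected spaces. If $\Z[\Omega X]$ and $\Z[\Omega Y]$ are equivalent as cocommutative bialgebras in $\Mod_\Z$, then $X\simeq Y$.
\end{corollary}

\begin{proof}
The functor $x^*\colon\Loc(X)\to\Mod_\Z$ is symmetric monoidal and conservative, and it has adjoints on both sides. So it is monadic. Its monad $x^*x_!$ is $\Z[\Omega X]\otimes(-)$, with the oplax structure induced by the diagonal of $\Omega X$. Under the duality, the counit $\Z[\Omega X]\to\Z$ corresponds to the morphism $c^*\colon\Mod_\Z\to\Loc(X)$ over $\Mod_\Z$.

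An equivalence of bialgebras is compatible with the counits. It therefore induces a $\Z$-linear symmetric monoidal equivalence $\Loc(X)\simeq\Loc(Y)$. We apply Theorem \ref{tannaka}.
\end{proof}

\subsection{Reconstruction from the simplicial coalgebra of chains}\label{simplicial}

In this subsection coalgebras are ordinary counital cocommutative coalgebras over $\Z$. We write $\Delta a=\sum a'\otimes a''$.

\begin{definition}
A simplicial coalgebra $C$ is \emph{connected} if the counit $\epsilon\colon C_0\to\Z$ is bijective. It is \emph{flat} if every $C_n$ is torsion-free.

Let $C$ be connected, and let $NC$ be its normalized chain complex with the Alexander--Whitney coproduct. The \emph{cobar construction} $\Cob C$ is the tensor algebra on generators $[a]$ of degree $|a|-1$, for $a\in NC$ of positive degree. Its differential is
$$D[a]=-[\partial a]+\sum(-1)^{|a_{(1)}|}[a_{(1)}][a_{(2)}],$$
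where $\sum a_{(1)}\otimes a_{(2)}$ is the reduced coproduct in $NC$. A map $C\to C'$ is a \emph{cobar equivalence} if $\Cob C\to\Cob C'$ is a quasi-isomorphism.
\end{definition}

For a reduced simplicial set $X$ let $\Z X$ be the flat connected simplicial coalgebra which in degree $n$ has the $n$-simplices as a grouplike basis. The next two constructions are due to \cite{RWZ}.

\begin{construction}
Let $C$ be connected and $H(C):=H_0(\Cob C)$. Define $\tau\colon C_1\to H(C)$ by $\tau(a)=\epsilon(a)+[a]$. The formula for $D$ shows that $\tau$ is the universal linear map from $C_1$ to an algebra such that
\begin{equation}\label{twist}
\tau(s_01)=1,\qquad\tau(d_1a)=\sum\tau(d_2a')\,\tau(d_0a'')\quad\text{for }a\in C_2.
\end{equation}
The counit $\epsilon$ satisfies (\ref{twist}), and by cocommutativity so does $(\tau\otimes\tau)\Delta$. Thus $H(C)$ is a cocommutative bialgebra, naturally in $C$, and $\tau$ is a map of coalgebras. For a reduced Kan complex $X$ we have $H(\Z X)=\Z[\pi_1X]$.
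\end{construction}

\begin{construction}
Let $C$ be flat and connected, and let an isomorphism of bialgebras $H(C)\cong\Z[\pi]$ be given, where $\pi$ is a group. Set $\widetilde C_n:=\Z[\pi]\otimes C_n$. The degeneracies and the faces $d_i$ for $i>0$ act on the second factor, and
$$d_0(g\otimes a):=\sum g\,\tau(d_2\cdots d_na')\otimes d_0a''.$$
These are maps of coalgebras, and the simplicial identities follow from (\ref{twist}). So $\widetilde C$ is a flat simplicial coalgebra, on which $\pi$ acts by left multiplication. It is natural for maps compatible with the identifications with $\Z[\pi]$. For a reduced Kan complex $X$ we have $\widetilde{\Z X}=\Z\widetilde X$.
\end{construction}

\begin{lemma}\label{cover}
A cobar equivalence $C\to C'$ compatible with the identifications with $\Z[\pi]$ induces a quasi-isomorphism $N\widetilde C\to N\widetilde{C'}$.
\end{lemma}

\begin{proof}
Let $E(C):=\Cob C\otimes NC$ be the acyclic cobar construction. It is a left $\Cob C$-module, and its augmentation to $\Z$ is a quasi-isomorphism. It has an increasing filtration with subquotients $\Cob C\otimes N_nC$, and each $N_nC$ is torsion-free. So $E(C)$ computes derived tensor products with $\Z$ over $\Cob C$.

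The complex $N\widetilde C$ is $\Z[\pi]\otimes NC$, and its differential on an element of degree $n$ is
$$g\otimes a\mapsto g\otimes\partial a+\sum g\,[d_2\cdots d_na']\otimes d_0a''.$$
This is the differential of $\Z[\pi]\otimes_{\Cob C}E(C)$. Hence $N\widetilde C\simeq\Z[\pi]\otimes^L_{\Cob C}\Z$, naturally in $C$. The right hand side is invariant under cobar equivalences.
\end{proof}

\begin{theorem}\label{rwz}
Let $X,Y$ be reduced Kan complexes. The following conditions are equivalent:
\begin{enumerate}
\item The Kan complexes $X$ and $Y$ are homotopy equivalent.
\item There is a zigzag of cobar equivalences of flat connected simplicial coalgebras between $\Z X$ and $\Z Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a reduced Kan complex $X$, the algebra $\Cob\Z X$ is naturally quasi-isomorphic to the chains on the loop space \cite{RZ}. So (1) implies (2).

Assume (2), and let $\pi:=\pi_1X$. The zigzag identifies the bialgebra $H(C)$ of each of its terms with $\Z[\pi]$. Passing to grouplike elements we obtain $\pi_1Y\cong\pi$. By Lemma \ref{cover} we get a zigzag of $\pi$-equivariant quasi-isomorphisms of flat simplicial coalgebras between $\Z\widetilde X$ and $\Z\widetilde Y$.

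Torsion-free abelian groups form a full symmetric monoidal subcategory of $\Mod_\Z$. So a flat simplicial coalgebra is a simplicial object of $\Coalg_\Z$, and we may form its geometric realization. Colimits in $\Coalg_\Z$ are computed in $\Mod_\Z$. Hence realization sends quasi-isomorphisms to equivalences, and it sends $\Z\widetilde X$ to $\Z[\widetilde X]$.

Thus $\Z[\widetilde X]\simeq\Z[\widetilde Y]$ in $\Fun(B\pi,\Coalg_\Z)$, and (1) follows from Corollary \ref{covers}.
\end{proof}

\appendix

\section{Torsor coalgebras over the integers}

In this appendix coalgebras are ordinary counital cocommutative coalgebras. Let $R$ be $\Z$ or a field, and let $\pi$ be a group. A \emph{$\pi$-torsor coalgebra} over $R$ is a nonzero coalgebra $P$, free as an $R$-module, with a right $\pi$-action such that the map
$$\beta\colon P\otimes R[\pi]\to P\otimes P,\qquad a\otimes g\mapsto\sum a'\otimes a''g$$
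is bijective.

\begin{lemma}\label{trivial}
If a $\pi$-torsor coalgebra $P$ has a grouplike element $e$, then $g\mapsto eg$ defines an isomorphism of coalgebras $R[\pi]\to P$.
\end{lemma}

\begin{proof}
The map $\beta$ is an isomorphism of left $P$-comodules. Let $W$ be an $R$-module. Applying the counit shows that the elements $z\in P\otimes W$ with $(\Delta\otimes\id)z=e\otimes z$ are exactly those of $e\otimes W$. So $\beta$ restricts to a bijection $e\otimes R[\pi]\to e\otimes P$.
\end{proof}

\begin{proposition}\label{minkowski}
Every $\pi$-torsor coalgebra $P$ over $\Z$ is isomorphic to $\Z[\pi]$. In particular, its grouplike elements form a basis.
\end{proposition}

\begin{proof}
A nonzero coalgebra over a field has a nonzero finite-dimensional subcoalgebra. Over an algebraically closed field it therefore has a grouplike element. So $\overline\F_p\otimes P\cong\overline\F_p[\pi]$ for all $p$, by Lemma \ref{trivial}.

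Let $P_0$ be the intersection of $P$ with a nonzero finite-dimensional subcoalgebra of $\Q\otimes P$. It has finite rank and lies in a free abelian group, so it is finitely generated and free. Since $P/P_0$ is torsion-free, $P_0$ is a subcoalgebra of $P$, and $\overline\F_p\otimes P_0$ is a subcoalgebra of $\overline\F_p[\pi]$. Every subcoalgebra of $\overline\F_p[\pi]$ is spanned by elements of $\pi$.

Hence the dual of $P_0$ is a nonzero finite flat $\Z$-algebra which is unramified at every prime. By Minkowski's theorem it is a product of copies of $\Z$. A ring homomorphism from it to $\Z$ is a grouplike element of $P_0$. We apply Lemma \ref{trivial}.
\end{proof}

\end{document}
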